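# The uniform Turán density of large cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complete 3-uniform hypergraph on $t$ vertices has uniform Turán density exactly $(t-3)/(t-2)$ for every sufficiently large $t$. Thus Rödl's 1986 construction is optimal for all large cliques.

## 1. Introduction

An $n$-vertex 3-graph is *$(d,\eta)$-dense* if every vertex set $U$ spans at least $d\binom{|U|}3-\eta n^3$ edges. The *uniform Turán density* $\pi_u(F)$ of Erdős and Sós [3] is the supremum of those $d$ for which, for every $\eta>0$, there are arbitrarily large $F$-free $(d,\eta)$-dense 3-graphs.

Colour the pairs of $[n]$ randomly with $t-2$ colours, and let $i<j<k$ be an edge when $ij$ and $ik$ have different colours. This construction of Rödl [12] gives
$$\pi_u(K_t^{(3)})\ge \frac{t-3}{t-2}.$$
Whether equality holds is a well-known problem; see Reiher's survey [11, Section 2]. The case $t=4$ was settled in 2026 by Kielak, Král', Lamaison, Liu, Shu and Wu [8] and by Bucić [1]. To my knowledge, the value was not known for any $t\ge5$, nor was the leading term of $1-\pi_u(K_t^{(3)})$ as $t\to\infty$. The local lemma, combined with [9], gives only the upper bound $1-1/(3et)$.

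**Theorem 1.** There is $t_0$ such that $\pi_u(K_t^{(3)})=\dfrac{t-3}{t-2}$ for all $t\ge t_0$.

The vertex-pair Turán density lies between Rödl's bound and $\pi_u$ [11], so Theorem 1 determines it for large cliques as well. We do not compute $t_0$, and the cases $5\le t<t_0$ remain open.

A *palette* is a set $P\subseteq\Omega^3$ with $\Omega$ finite. A 3-graph *admits* $P$ if it has a vertex order and a pair colouring $\chi$ such that $(\chi(ij),\chi(ik),\chi(jk))\in P$ for every edge $i<j<k$. Lamaison [9, Theorem 1.1] proved that $\pi_u(F)$ is the supremum of $|P|/|\Omega|^3$ over the palettes that $F$ does not admit. Taking complements, Theorem 1 follows from the next statement.

**Theorem 2.** Let $t$ be sufficiently large, let $(\Omega,\mu)$ be a finite probability space, and let $B\subseteq\Omega^3$ satisfy $\mu^3(B)<1/(t-2)$. Then the pairs of $[t]$ have a *good colouring*, that is, a colouring $\chi$ with $(\chi(ij),\chi(ik),\chi(jk))\notin B$ for all $i<j<k$.

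**Method.** Our argument loosely resembles that of Garbe, Král' and Lamaison [4]. They separate the left, top and right roles in an ordered triple, turn the density hypothesis into an additive inequality between three role parameters, and then fix representatives in stages. We work with pairs of roles.

Pairs of colours that exclude almost every third colour are of three kinds, and their densities satisfy the additive inequality (3) below. A packing lemma shows that all other forbidden triples cost nothing. The inequality then leaves room to spare unless the left–top or the top–right kind dominates, and we treat that case exactly. Since there are no spare vertices, we use random selection, whereas [4] uses Ramsey selection.

## 2. Tools

**The local lemma.** Consider either independent finite random variables, or independent uniformly random bijections between disjoint finite sets. An *assignment* prescribes the value of a variable or the image of a point. Its *elements* are that variable, or that point and its image. An *atomic event* $E$ is a conjunction of assignments, and $|E|$ is its number of elements.

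A family of atomic events can be avoided if
$$\sum_{E\ni v}2^{|E|}\Pr(E)\le\tfrac12\qquad\text{for every element }v. \tag{1}$$
This is the lopsided local lemma with parameters $2^{|E|}\Pr(E)$; see [7] for bijections. For independent variables, conditioning on avoidance multiplies the probability of an event determined by $s$ variables by at most $2^s$ [6].

A *load* is a sum $X=\sum_E w_{X,E}1_E$ with weights in $(0,1]$, over atomic events with at most two assignments. We require that any two of its events are mutually exclusive or involve no common variable or bijection.

**Lemma 3.** For every $c>0$ there is $\gamma>0$ with the following property. Suppose we are given loads, and forbidden atomic events with at most four assignments each, such that:

- the forbidden events at each element have total probability at most $2^{-10}$;
- $\mathbb EX\le\gamma$ for every load $X$;
- $\sum_X\sum_{E\ni v}w_{X,E}^2\Pr(E)\le\gamma$ for every element $v$.

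Then some outcome avoids all forbidden events and has all loads at most $c$.

*Proof.* For a load $X$ and $\sigma\in\{1,\frac12,\frac14,\dots\}$, let $p$ be the total probability of its events with weight in $(\sigma/2,\sigma]$. Put $k=\lfloor100p+c\sigma^{-1/2}/10\rfloor$, and also forbid every conjunction of $k+1$ of these events. Avoiding these conjunctions gives $X\le200\gamma+c/2\le c$.

The conjunctions using a given $E$ contribute to (1) at most
$$16\Pr(E)\frac{(16p)^k}{k!}\le16\Pr(E)\,2^{-k}=O_c\big(w_{X,E}^2\Pr(E)\big).$$
Here we used $100p\le k+1$ and $(k+1)^k\le e^kk!$. The original forbidden events contribute at most $1/4$. So (1) holds for small $\gamma$. ∎

**Independent transversals** (Glock and Sudakov [5, Theorem 1.2]). For every $\kappa>0$ there is $\gamma>0$ such that the following holds. Take finitely many finite probability spaces, with a conflict relation between every two. Suppose each point conflicts with measure at most $\gamma$ in each other space. Suppose also that, for each space, its conflict densities with the others sum to at most $1-\kappa$. Then one can choose a point from every space without conflicts. This weighted form follows by blowing the spaces up to a large common size.

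**Conflict-free matchings** (a special case of Delcourt and Postle [2, Theorem 1.16]). Fix $C,\eta>0$ and let $L$ be large. Take a bipartite graph with left degrees at least $(1+\eta)L$ and right degrees at most $L$. Declare some three-edge matchings to be conflicts, so that each edge is in at most $CL^2$ conflicts and each two edges are in at most $C$. Then some matching covers the left side and contains no conflict.

**Poisson processes.** Let $F$ be a function of a Poisson process of intensity $\lambda$, and let $D_yF$ be its change when a point $y$ is added. We use the Mecke formula and the Poincaré inequality $\operatorname{Var}F\le\int\mathbb E(D_yF)^2\,d\lambda$ [10]. We also use Wu's inequality [13]: if $|D_yF|\le\beta$ and $\int(D_yF)^2d\lambda\le v$ always hold, then
$$\Pr(F>\mathbb EF+r)\le\exp\Big(-\frac r{2\beta}\log\Big(1+\frac{\beta r}v\Big)\Big).$$

## 3. Two cases

Replace $\mu$ by a probability measure minimising $\varepsilon=\mu^3(B)$, and restrict $\Omega$ to its support. By Lagrange multipliers, the three sections of $B$ at any colour $x$ satisfy
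$$\mu^2B(x,\cdot,\cdot)+\mu^2B(\cdot,x,\cdot)+\mu^2B(\cdot,\cdot,x)=3\varepsilon<\frac3{t-2}. \tag{2}$$
When sampling colours, we attach an independent uniform label from $[0,1]$, which $B$ ignores. So we may treat $\mu$ as atomless.

Identify sets with their indicators, and define
$$W_1(x,y)=\int B(x,y,z)\,dz,\quad W_2(x,z)=\int B(x,y,z)\,dy,\quad W_3(y,z)=\int B(x,y,z)\,dx.$$

**Proposition 4.** For every $\xi>0$ and all large $t$, a good colouring exists if $\int W_i(1-W_i)>\xi/t$ for both $i=1$ and $i=3$.

**Proposition 5.** There is $\xi>0$ such that, for all large $t$, a good colouring exists if $\int W_1(1-W_1)\le\xi/t$.

Reversing the order of $[t]$ exchanges the roles of $W_1$ and $W_3$. Hence these two propositions imply Theorem 2.

## 4. A packing lemma

**Lemma 6.** Fix $M$, $C$ and $0<\eta<1$. Let $G$ be an $\mathbb F_2$-vector space of sufficiently large size $n$. Let $H$ be a 3-graph on $V_1\sqcup\dots\sqcup V_M$ with maximum degree at most $Cn$, where $(1+\eta)n\le|V_\beta|\le Cn$. Suppose that for all distinct $x,y$ and all $\beta$, at least $\eta n$ vertices $z\in V_\beta$ satisfy $xyz\notin H$. Then there are injections $\psi_\beta:G\to V_\beta$ such that no edge has the form $\{\psi_\alpha(g),\psi_\beta(h),\psi_\gamma(g+h)\}$.

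*Proof.* Fix a large power of two $L$, and let $n\to\infty$. Constants in $O(\cdot)$ depend only on $M,C,\eta$, while those in $O_L(\cdot)$ may also depend on $L$. Write $G=S\times S'$ with $|S'|=L$ and $|S|=N=n/L$. The elements of $S$ are *sites*.

Two vertices are *linked* if their codegree is at least $n/L^2$. The graph of linked pairs has maximum degree at most $2CL^2$. Two vertices are *close* if their distance in this graph is at most two.

**Step 1: a pool.** Put each vertex into a pool independently with probability $L^{-3}$. Set $w(x)=L^3$ for pool vertices, and $w(x)=1$ for the other vertices, which we call *main*.

Delete all vertices linked to a pool vertex, and all $x$ with $\sum_{xyz\in H}w(y)w(z)>Kn$. Deletion of $x$ is independent of whether $x$ is in the pool, and has probability at most $2C/L+4C/K$. Take $K=O(1)$ large. By the Chernoff and Markov inequalities, we can fix an outcome in which the remaining pool vertices $P_\beta$ and main vertices $U_\beta$ of $V_\beta$ satisfy:

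- $|U_\beta|\ge(1+\eta/2)n$ and $|P_\beta|\le2Cn/L^3$;
- every pair $xy$ has at least $\eta n/(4L^3)$ vertices $z\in P_\beta$ with $xyz\notin H$;
- $\sum_{z:xyz\in H}w(z)\le3n/L^2$ for every unlinked pair $xy$.

All remaining linked pairs consist of main vertices.

**Step 2: clusters.** A *token* is a pair $(x,a)$ of a remaining vertex and a site. Its weight is $\Lambda w(x)/N$, where $\Lambda$ is a large constant depending only on $C$ and $\eta$. The weight $\operatorname{wt}$ of a set of tokens is the product of their weights.

A *trio* consists of three tokens whose sites sum to zero and whose vertices form an edge with no linked pair. We have three bounds on total weights:

- all tokens together have weight $O(LN)$;
- the pairs completing a given token to a trio have weight at most $\Lambda^2KL$;
- the tokens completing a given pair to a trio have weight at most $3\Lambda/L$.

A *book* consists of 20 trios sharing two tokens. A *fan* consists of $T=\lceil10\Lambda^2KL\rceil$ trios that share one token and are otherwise disjoint. Books and fans are *clusters*. In a cluster-free set of tokens, every pair is in fewer than 20 trios and every token is in at most $40T$.

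Build a cluster through a given token by starting from a trio containing that token. Omitting the weight of the token itself, these clusters have total weight at most
$$O(L\cdot L^{-19})+\frac{3(\Lambda^2KL)^T}{(T-1)!}\le L^{-17}.$$

**Step 3: pool tokens.** For each site $a$ and each $\beta$, draw a list of $4L$ independent uniform vertices of $P_\beta$. Let $J$ be the resulting set of tokens. Let $J'$ be an independent copy, conditioned to be cluster-free. This conditioning is possible by (1) and Step 2, because $4L/|P_\beta|\le16L^3/(\eta N)$.

Fix $\beta$ and write $p=|P_\beta|$. The probability that, for some $s\le N/L^4$, some $s$ of its $2N$ lists cover fewer than $2Ls$ vertices is at most
$$\sum_s\binom{2N}s\binom p{2Ls}\Big(\frac{4Ls}p\Big)^{4Ls}\le\sum_s\Big(2e\,(s/N)^{2L/5-1}\Big)^s=o(1).$$
By Hall's theorem, the following therefore holds with high probability.

> (H) For each $\beta$, from any at most $N/L^4$ lists one can select $2L$ vertices per list, all distinct.

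**Step 4: main tokens.** Put each site into a set $R$ independently with probability $L^{-5}$. A site $a$ *suits* a linked pair $xy$ if $a\in R$ and no $(z,a)\in J$ has $xyz\in H$. Let $f_{xy}(a)$ be the indicator of this event divided by its probability. These variables have mean 1, are $O_L(1)$, and are independent across sites.

Properly colour the graph of linked pairs with $O_L(1)$ colours. Choose a site $\phi(y)$ for each main vertex $y$, one colour class at a time, as follows. Put
$$F_y(a)=\prod_x f_{xy}(a+\phi(x)),$$
where $x$ runs over the earlier vertices linked to $y$. If the average of $F_y$ is within $N^{-1/3}$ of 1, choose $\phi(y)$ with probability proportional to $F_y$. Otherwise $y$ *fails*, and $\phi(y)$ is uniform.

By the bounded differences inequality and a union bound, with probability $1-\exp(-N^{1/4})$ the pair $(R,J)$ is such that no $y$ can fail when the sites $\phi(x)$ in $F_y$ are distinct.

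Let $\mathcal T$ consist of $J$, $J'$ and the tokens $(y,\phi(y))$. A set $Y$ of tokens with distinct main vertices is *generic* if close vertices have different sites, and different linked pairs have different site sums.

**Claim.** For bounded sets $Y$ of main tokens and $Z$ of pool tokens,
$$\Pr(Y\cup Z\subseteq\mathcal T)=O_L\big(N^{-|Y|}\operatorname{wt}(Z)\big).$$
If $Y$ is generic, this probability is at most $(1+o(1))N^{-|Y|}\operatorname{wt}(Z)$, with asymptotic equality when $Z=\emptyset$.

To prove this, close the vertex set of $Y$ under taking earlier linked vertices. This gives a bounded set $X$. Given $(R,J)$, any prescription $(a_x)_{x\in X}$ of sites has probability $O_L(N^{-|X|})$. Together with $\Pr(Z\subseteq J\cup J')\le\operatorname{wt}(Z)$, this gives the first bound.

If $Y$ is generic, all but an $O_L(1/N)$ fraction of its extensions to $X$ are generic. Outside the negligible exceptional event above, a generic extension has conditional probability
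$$(1+o(1))N^{-|X|}\prod_{xy\subseteq X\text{ linked}}f_{xy}(a_x+a_y).$$
The factors belong to distinct sites, so the product has mean 1. Weighting by this product keeps the entries of $J$ independent, and restricts each entry to a subset of its pool of density at least $\eta/(8C)$. The conditioning of $J'$ costs a factor 2 per entry. The constant $\Lambda$ absorbs both factors, which proves the claim.

**Step 5: few sites are exceptional.** A site is *spoiled* if it carries a token of a cluster contained in $\mathcal T$. A site is *poor* if it receives any of the following:

- fewer than $(1+\eta/4)L$ vertices of some $U_\beta$;
- a failed vertex;
- a vertex of a linked pair $uv$ for which $\phi(u)+\phi(v)$ is spoiled.

We may ignore clusters that repeat a main vertex. Call a cluster *degenerate* if its main tokens are not generic, or if one of its sites is zero or equals the site sum of a linked pair in it. Degenerate clusters have total weight $O_L(1)$, because each degeneracy loses a factor $O_L(1/N)$ in the count of Step 2. We check this for both kinds of cluster.

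A book is nondegenerate unless its first trio has a zero or repeated site, or a later vertex is close to an earlier one. Such a later vertex has only $O_L(1)$ choices.

In a fan the sites are $a$, $b_i$ and $a+b_i$, with $a$ and the $b_i$ free. A sum of at most four of these vanishes identically only for a trio, or for the four non-central tokens of two trios. A trio has no linked pair. In the second case, a degeneracy requires both non-central vertices of one trio to be linked to those of the other, which leaves $O_L(1)$ choices for them. Every other linear relation holds for a $1/N$ fraction of the choices of sites.

By the claim, the expected number of clusters in $\mathcal T$ is $O(L^{-16}N)$. So the expected number of spoiled sites is $O(L^{-15}N)$.

Next take a nondegenerate cluster, one of its sites $a$, and a linked pair $uv$ with site sum $a$. The pair is not contained in the cluster. If $u$ or $v$ is close to a vertex of the cluster, the possible new tokens have total weight $O_L(1/N)$. Otherwise the enlarged set is generic, and they have total weight $O(L^2n/N)=O(L^3)$. Degenerate clusters again contribute $O_L(1)$ in all. So the expected number of linked pairs with a spoiled site sum is $O(L^{-12}N)$.

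The claim also shows that each vertex fails with probability $O_L(1/N)$. By factorial moments, it shows that the number of vertices of $U_\beta$ at a given site is asymptotically Poisson with mean at least $(1+\eta/2)L$. This number is below $(1+\eta/4)L$ with probability $e^{-\Omega(L)}+o(1)$.

Altogether, the expected number of sites that are spoiled, poor or in $R$ is $O(L^{-5}N)$. Fix an outcome with at most $N/L^4$ such sites in which (H) holds.

**Step 6: the matching.** Using (H), choose pairwise disjoint sets $A_\beta(a)\subseteq V_\beta$ as follows.

- At an unspoiled site in $R$, take $2L$ vertices from the list in $J$.
- At a spoiled site, or a poor site outside $R$, take $2L$ vertices from the list in $J'$.
- At any other site $a$, take $U_\beta\cap\phi^{-1}(a)$.

The chosen tokens are cluster-free. Indeed, a cluster would have only spoiled sites, and so would lie in $J'$.

Suppose three chosen tokens have site sum zero and their vertices form an edge $xyz$. If $xy$ were linked, then $\phi(x)+\phi(y)$ would be unspoiled and would suit $xy$. The token of $z$ would then lie in $J$, a contradiction. So the three tokens form a trio.

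Join each $(\beta,(a,a'))\in[M]\times G$ to all of $A_\beta(a)$. Left degrees are at least $(1+\eta/4)L$, and right degrees are at most $L$. A three-edge matching is a conflict if its $G$-coordinates sum to zero and its right ends form an edge of $H$. Each edge is in at most $40TL=O(L^2)$ conflicts, and each two edges are in at most 20. The Delcourt–Postle theorem gives the injections. ∎

## 5. Proof of Proposition 4

Choose $1/m_0\ll\theta\ll\kappa\ll\xi$. Implicit constants may depend on $\xi$. Choose a power of two $n$ with $m=\lceil t/n\rceil\in[m_0,2m_0]$. Split $[mn]\supseteq[t]$ into $m$ intervals, and identify each with an $\mathbb F_2$-vector space $G$ of size $n$.

A *block* is a pair $(r,s)$ with $1\le r\le s\le m$. Given disjoint finite sets $V_{rs}$ of colours, let $H$ consist of the triples of distinct $x\in V_{rs}$, $y\in V_{ru}$, $z\in V_{su}$ with $r\le s\le u$ and $(x,y,z)\in B$.

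If Lemma 6 applies to $H$, give the pair $\{(r,g),(s,h)\}$ the colour $\psi_{rs}(g+h)$. The three pairs of any triangle get distinct colours whose arguments sum to zero, so this colouring is good. It remains to construct the sets $V_{rs}$.

**Hard pairs.** Colours $x,y$ in blocks $\alpha,\beta$ form a *hard pair* if, in some block, the colours that would complete them to an edge of $H$ have measure greater than $1-\theta$. Let $p_{\alpha\beta}$ be the measure of the hard pairs. It is always $O(1/t)$, and it is zero if the blocks share no index.

Put $a_i=t\,\mu^2\{W_i>1-\theta\}$. For distinct off-diagonal blocks sharing an index, $tp_{\alpha\beta}$ equals $a_1$ if that index is the smaller one in both. It equals $a_3$ if the index is the larger one in both, and $a_2$ otherwise.

Each of the three cylinders $\{W_i>1-\theta\}\subseteq\Omega^3$ has at least a $1-\theta$ fraction of its measure in $B$. By (2), two of them meet in measure $O(t^{-2})$. Hence
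$$a_1+a_2+a_3\le1+O(\theta). \tag{3}$$
For $i=1,3$ we also have $(1-\theta)^2a_i\le t\int W_i^2<t\varepsilon-\xi$. So there are $a,b,c\ge0$ with $a+b+c=1$ and $a,c\le1-\xi/2$ that bound $a_1,a_2,a_3$ from above, respectively, up to $O(\theta)$.

For $\beta=(r,s)$ with $r<s$, counting the blocks of each kind gives
$$\sum_\alpha np_{\alpha\beta}\le1-\Delta_\beta+O(\theta),\qquad\text{where }\Delta_\beta=\frac{ra+(s-r)b+(m-s)c}m.$$
Call $\beta$ *urgent* if $\Delta_\beta\le\kappa$. Since $a+b\ge\xi/2$ and $b+c\ge\xi/2$, every index lies in $O(\kappa m)$ urgent blocks.

**Sampling.** We use the random-order selection of Caro and Wei. Generate Poisson candidates in four successive stages, in uniformly random order within each stage:

1. intensity $\theta^2n\mu$ in every block;
2. intensity $2n\mu$ in every diagonal block;
3. intensity $(1+\sqrt\kappa)n\mu$ in every urgent block;
4. intensity $\kappa^{-1}n\mu$ in every other off-diagonal block.

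Keep a candidate if it forms no hard pair with an earlier candidate, kept or not.

In expectation, a diagonal block keeps at least $(2-O(\theta))n$ candidates, and an urgent block keeps at least $(1+\sqrt\kappa-O(\kappa))n$. For any other block $\beta$, put $u=\sum_{\alpha\text{ urgent}}np_{\alpha\beta}=O(\kappa)$. By Jensen's inequality, the expected number kept is at least
$$n\,e^{-(1+\sqrt\kappa)u-O(\theta)}\int_0^{1/\kappa}e^{-\tau(1-u-\kappa/2)}\,d\tau\ge(1+\kappa/4)n.$$
By (2), each colour has a Poisson number of hard partners, with bounded mean. The Poincaré inequality shows that all these counts are within $o(n)$ of their means with high probability.

With high probability, every non-hard pair of candidates has, in every block, at least $\theta^3n/2$ first-stage candidates that do not complete it to an edge. This follows from Chernoff's inequality. Also, with high probability only $O(\theta^4n)$ first-stage candidates per block are rejected.

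Finally, the expected number of edges of $H$ is $O_{m_0}(n^2)$. For large $C$, with probability at least $1/2$, at most $\theta^3n/20$ vertices have degree above $Cn$. Delete them. Lemma 6 now applies with $\eta=\theta^3/4$. ∎

## 6. Proof of Proposition 5

Choose
$$1/t\ll\xi\ll\sigma\ll c\ll\kappa\ll1/K\ll1/Q\ll\delta\ll1,$$
with $Q$ and $1/\delta$ integers. Put $\zeta=\xi^{1/3}$, $q=t-2$ and $W=W_1$. Implicit constants may depend on $\delta,Q,K$, unless they are called absolute.

*Row $i$* consists of the pairs $ij$ with $j>i$, and $j$ is the *column* of such a pair. We first colour the top $\lfloor\kappa t\rfloor$ rows, where there is little or no room to spare, and then the rest.

### 6.1. Arcs and special colours

Write $x\to y$, and call $(x,y)$ an *arc*, if $W(x,y)>1-1/Q$. Let $A$ be the set of arcs. Two colours joined by an arc in either direction are *neighbours*.

Let $B^\circ$ be the set of $(x,y,z)\in B$ with $(x,y)\notin A$, and put $W^\circ=W(1-A)$. Define
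$$\ell(z)=q^2\mu^2B^\circ(\cdot,\cdot,z),\qquad m^\circ=\int\ell=q^2\int W^\circ,\qquad m_A=q^2\int_A(1-W).$$
The hypothesis gives $m^\circ,m_A=O(\xi t)$. Since $q\varepsilon<1$,
$$q^2\mu^2(A)<q-m^\circ+m_A. \tag{4}$$

For colours $z_1,\dots,z_Q$, consider the arcs $(x,y)$ such that $(x,y,z_r)\notin B$ for some $r$. For independent random $z_r$, their expected measure is $\int_A(1-W^Q)\ge Qm_A/(2q^2)$. By averaging, we can fix $z_1,\dots,z_Q$ and a subset $A^*$ of these arcs with
$$m^*:=q^2\mu^2(A^*)=\max\Big\{0,\ \frac{Qm_A}2+\frac1t\sum_r\ell(z_r)-\frac{Qm^\circ}t\Big\}.$$
Put $m=m^*+m^\circ$. Let $\nu$ be $\mu$ plus a mass $1/t$ at each $z_r$. Since $\ell\le3q$, we have
$$m=O(\xi t),\qquad m_A\le2m/Q,\qquad\int\ell\,d\nu\le2m. \tag{5}$$

### 6.2. The colours of one row

For a finite set $I$ of colours and $x\in I$, put
$$\deg(x)=\sum_{y\in I\setminus x}\big(W^\circ(x,y)+W^\circ(y,x)\big).$$
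For any colour $z$, put $h_I(z)=t^{-2}\sum_{x\ne y\in I}B^\circ(x,y,z)$. A point of $I$ is *free* if no other point of $I$ is its neighbour.

**Lemma 7.** There is a random finite set $I$ with $\mathbb E|I|>q$, equipped with disjoint arcs of $A^*$, called *gadgets*, and with an integer *level* in $[-\delta^{-2},\delta^{-2}]$ for each point. It always satisfies (a)–(c), and its distribution satisfies (d) and (e).

- **(a)** The two points of a gadget have no other neighbours in $I$. Every arc between two points outside gadgets goes from a higher level to a lower one.
- **(b)** The number of gadgets plus $\sum_x\deg(x)$ is at most $\zeta t$. All degrees are at most $K$, and $\int h_I^3\,d\nu\le t^{-2}$.
- **(c)** If $|I|\ge t/2$, then at least $\delta t/3$ points are free.
- **(d)** For $f\ge0$, the expected sum of $f$ over $r$-tuples of distinct points of $I$ is at most $C_rt^r\int f$, where $C_r$ depends only on $r$.
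- **(e)** For each $g:\Omega\to[0,1]$, with probability $1-t^{-\omega(1)}$ we have $\sum_{x\in I}g(x)\le O(t\int g)+t^{1/20}$.

*Proof.* For a colour $x$, let $d$ be $q$ times the measure of its two-way neighbours. Let $a$ and $b$ be $q$ times the measures of its one-way in-neighbours and one-way out-neighbours. Put $s=a+b$ and $D=\max(d,1/10)$. By (2), $2d+s\le4$. Also $\int(d+s/2)=q\mu^2(A)$.

**Construction.** Take a Poisson process of points $(x,\tau)\in\Omega\times[0,\infty)$ with intensity $q\,d\mu\,d\tau$. Mark each point *eligible* independently with probability $e^{-(D-d)\tau}$. Round $r$ is the time interval $[(r-1)\delta,r\delta)$.

For a point in a round $r\le\delta^{-2}$, the points in rounds $2,\dots,r-1$ are *old*. For points in later rounds, nothing is old. There is one exception. If round 1 has fewer than $\delta t/2$ eligible points with no neighbour in round 1, then nothing is old for any point. By the Poincaré inequality, the exception has probability $o(1)$.

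Keep an eligible point $x$ of round $r$ in each of the following cases. Earlier points count whether or not they were kept.

- It has no earlier neighbour. Give it level 0.
- It has earlier neighbours, and all are old one-way out-neighbours. Give it level $r$.
- It has earlier neighbours, and all are old one-way in-neighbours. Give it level $-r$.

Suppose two eligible points of round 1 form an arc of $A^*$ and have no other neighbours in round 1. Make them a gadget, and add the later one at level 0. The earlier one is already kept.

Call the resulting set $I_0$. It satisfies (a). A point at time $\tau\ge\delta$ is kept only if it is eligible and has no earlier two-way neighbour, which has probability $e^{-D\tau}\le e^{-\tau/10}$. Applying this to the latest point of a tuple, the Mecke formula gives (d) for $I_0$.

**Expected size.** Let $\tau'$ be the total length of the old rounds at time $\tau$, and put $k(\tau)=e^{-a\tau}+e^{-b\tau}-e^{-s\tau}$. This function is nonincreasing and at most 1. Ignoring the exception, $(x,\tau)$ is kept with probability
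$$e^{-D\tau-s(\tau-\tau')}k(\tau')\ge e^{-D\tau}\big(k(\tau)-s(\tau-\tau')\big).$$
The exception depends only on round 1, and it matters only if $x$ has a one-way neighbour at a time in $[\delta,\tau)$. So it reduces this probability by at most $o(1)\,s\tau e^{-\tau/10}$.

We have $\tau-\tau'\le2\delta$ for $\tau<1/\delta$. For small $\delta$, the integral over $\tau$ of the probability of being kept is therefore at least
$$\frac1{D+a}+\frac1{D+b}-\frac1{D+s}-\frac s{50}\ \ge\ \frac1{D+s/2}+\frac s{(2D+s)(D+s)}-\frac s{50}\ \ge\ 2-d-\frac s2 .$$
To check the last inequality, note that the second fraction in the middle expression is at least $s/20$.

- If $D=d$, use $1/u\ge2-u$.
- If $D=1/10$ and $s\le0.8$, the first fraction is at least 2.
- If $D=1/10$ and $s>0.8$, the first fraction is at least $1.9-s/2$, and the second exceeds $0.19\ge0.1+s/50$.

The expected number of gadgets is at least $\delta^2m^*/3$. By (4) and (5),
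$$\mathbb E|I_0|\ge2q-q^2\mu^2(A)+\delta^2m^*/3>q+\delta^2m/4. \tag{6}$$

**Pruning.** Let $X$ be the number of gadgets plus the sum of the degrees in $I_0$. It is at most a sum, over pairs of points, of a bounded kernel whose integral is $O(m/t^2)$ and whose sections have integral $O(1/t)$. Expanding and using (d), we get $\mathbb EX=O(m)$ with an absolute constant, and
$$\mathbb E\big[|I_0|X^2\big]=O\big(tm(m+1)\big).$$
Similarly, $\mathbb E[|I_0|\,h_{I_0}(z)^3]=O(\ell(z)/t^3)$. Indeed, the first pair contributes $O(\ell(z))$. By (2), each further pair contributes $O(t)$, as does the factor $|I_0|$.

If $X>\zeta t$ or $\int h_{I_0}^3\,d\nu>t^{-2}$, put $I=\emptyset$. By Markov's inequality and (5), this loses
$$O\Big(\frac{m(m+1)}{\zeta^2t}+\frac mt\Big)=O(\zeta m)$$
points in expectation. Otherwise obtain $I$ by deleting the at most $X/K$ points of degree above $K$.

The total expected loss is at most $\delta^2m/4$, so $\mathbb E|I|>q$ by (6). Property (b) holds by construction. Property (c) holds because of the isolated eligible points of round 1, or, in the exceptional case, because all points outside gadgets are free.

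**Concentration.** It suffices to prove (e) for $I_0$. Put $\bar g=q\int g$ and $\rho=(\bar g+t^{1/20})/\log^3t$. With probability $1-t^{-\omega(1)}$, no point is kept after time $\log^2t$. For an integer $j\le\log^2t$, let
$$Y_j=q\int g(x)\,e^{-(D-d)j}\,1[x\text{ has no two-way neighbour before time }j]\,dx.$$
Then $\mathbb EY_j\le e^{-j/10}\bar g$. Wu's inequality, with $\beta=2$ and $v=4j\bar g$, gives $Y_j\le e^{-j/10}\bar g+\rho$ with probability $1-t^{-\omega(1)}$.

Given the process before time $j$, the contribution of $[j,j+1)$ is dominated by a Poisson sum with mean $Y_j$ and terms in $[0,1]$. It exceeds $2Y_j+\rho$ with probability at most $e^{-\rho}$. Summing over $j$ proves (e). ∎

### 6.3. The colours of the top rows

Put $k=\lfloor\kappa t\rfloor$. We choose sets $I_1,\dots,I_k$ satisfying (a)–(c), with $|I_i|=t-i$. Write $h_i=h_{I_i}$. For $x\in I_i$, put
$$g_x(z)=\frac1{2t}\sum_{y\in I_i\setminus x}\big(B^\circ(x,y,z)+B^\circ(y,x,z)\big).$$
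By (b), $\int h_i\le\zeta/t$ and $\int g_x=O(1/t)$. We shall ensure that
$$\sum_{i'<i}h_{i'}(z)\le\sqrt\zeta\qquad(z\in I_i), \tag{7}$$
$$\sum_{z\in I_i}h_{i'}(z)=O(\zeta)\qquad(i'<i), \tag{8}$$
$$\sum_{i>i'}\sum_{z\in I_i}g_x(z)=O(\sqrt\kappa\,t)\qquad(x\in I_{i'}). \tag{9}$$

Since $\mathbb E|I|>t-2$, some outcome of Lemma 7 has at least $t-1$ points. Trim it to obtain $I_1$. We always trim non-free points first, which preserves (c).

For $i\ge2$, let $Z_i$ consist of the colours $z$ that violate (7) or have $h_{i'}(z)>t^{-1/10}$ for some $i'<i$. By (b),
$$\mu(Z_i)\le(i-1)\big(\sqrt\zeta/t+t^{-1.7}\big).$$
By (d), a fresh sample $I$ therefore has $\mathbb E|I\setminus Z_i|>q-(i-1)/4$.

Let $\mathcal E_i$ be the event that $|I\setminus Z_i|\ge t-i$ and that (e) holds for the constant function 1, for all earlier $g_x$, and for all $\min(1,t^{1/10}h_{i'})$ with $i'<i$. Outcomes violating one of these instances of (e) contribute $o(1)$ to the expected size, by (d) and Cauchy–Schwarz. All other outcomes have $|I|=O(t)$. Since $t-i-1=q-(i-1)$, it follows that $\Pr(\mathcal E_i)=\Omega(i/t)$.

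Sample $I$ conditionally on $\mathcal E_i$, and trim $I\setminus Z_i$ to obtain $I_i$. Then (7) and (8) hold.

For an earlier point $x$, the sum $\sum_{z\in I}g_x(z)$ has second moment $O(1)$ by (d). Conditionally on $\mathcal E_i$, its mean is thus $O(\sqrt{t/i})$, and its value is $O(t^{1/20})$. Azuma's inequality and a union bound give (9) with high probability. Fix such sets.

### 6.4. Arranging the top rows

Put $u=\lfloor\delta t/(100Q)\rfloor$. Split the last $2Qu$ vertices into consecutive *matched pairs*. For each $r\in[Q]$, give $u$ of these pairs the colour $z_r$.

For each $i\le k$, divide the columns of row $i$ and the points of $I_i$ into corresponding cells.

- The columns $i+1,\dots,\lfloor\delta t/20\rfloor$ form a cell, which receives free points.
- For each $r$, the $u$ matched pairs assigned $z_r$ form a cell. It receives $u$ ordered pairs $(x,y)$ with $(x,y,z_r)\notin B$. Put every gadget into one such cell, and fill up greedily with pairs of free points. This is possible because (b) gives $h_i(z_r)\le t^{-1/3}$.
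- At least $\delta t/4$ free points remain. Redistribute them evenly among the levels. Each level then forms a cell, and these cells occupy the remaining columns in intervals, in increasing order of level.

All cells have size $\Omega(t)$. Arrange each cell by an independent uniformly random bijection. By (a), $(\chi(ij),\chi(il))$ is never an arc when $j<l$ is not a matched pair.

Call $(x,y)$ *big* if $W^\circ(x,y)\ge\sigma$. Each $I_i$ has at most $\zeta t/\sigma$ big pairs, and each point lies in at most $K/\sigma$. We apply Lemma 3 with two kinds of forbidden events and two kinds of loads.

*Forbidden triples.* Forbid every way of giving $i<i'<j$, with $i'\le k$, a colour triple in $B$. Such a triple lies in $B^\circ$, and each of these events has probability $O(t^{-3})$. Their total probability is:

- $O(\zeta)$ at a position, by (8);
- $O(\sqrt\zeta)$ at a point used as the third colour, by (7);
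- $O(\sqrt\kappa)$ at a point used as the first or second colour, by (9).

*Forbidden collisions.* Forbid two rows from placing big pairs on the same unmatched pair of columns. At each element these events have total probability $O(\zeta/\sigma^2)$.

*Pair loads.* For each unmatched pair $j<l$ with $j>k$, sum those values $W^\circ(\chi(ij),\chi(il))$, over $i\le k$, that are below $\sigma$. The mean is $O(\zeta)$. The sum of squared weights in Lemma 3 is $O(\sigma)$ at each element, by (b).

*Column loads.* For each column $j$, sum over the top rows the number of big pairs containing $\chi(ij)$, and divide by $t$. The mean is $O(\zeta/\sigma)$, and the sums of squared weights are $o(1)$.

Lemma 3 gives an arrangement with no forbidden event and all loads at most $c$. All fully coloured triples are then good.

For an unmatched pair $j<l$ with $j>k$, define its *list* as the set of colours compatible with all top rows. Call the pair *damaged* if some top row places a big pair on it. An undamaged list has measure at least $1-c$. A damaged list has measure at least $1/Q-c$. Every vertex lies in at most $ct$ damaged pairs.

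### 6.5. The remaining rows

We now work in the finite colour set, as labels are no longer needed. Call $z$ *ordinary* if $\ell(z)\le\sqrt\xi\,t$ and $W_2(z_r,z)\le c$ for every $r$. By Markov's inequality and (2), the other colours have measure at most $c$. Remove them from all lists.

Colour the rows $j=t-1,t-2,\dots,k+1$ in turn. In row $j$ we need colours $x_l=\chi(jl)$ from the lists such that $(x_l,x_{l'},\chi(ll'))\notin B$ for all $j<l<l'$.

If $\{j,j+1\}$ is matched, it already has some colour $z_r$. Remove from each list $l$ the colours $x$ with $(z_r,x,\chi(j+1,l))\in B$. These have measure at most $c$, because $\chi(j+1,l)$ is ordinary.

Every remaining conflict comes from an arc or from $B^\circ$. For a colour $x$ at $l$, let $e_{ll'}(x)$ be the measure of the colours at $l'$ that have a $B^\circ$-conflict with it. For fixed $l$, all but at most one of the colours $\chi(ll')$ are ordinary. Hence
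$$\sum_{l'}\int e_{ll'}=O(\sqrt\xi).$$
Remove from list $l$ all $x$ with $\sum_{l'}e_{ll'}(x)>\xi^{1/4}$. Undamaged lists still have measure at least $1-4c$, and damaged lists at least $1/(2Q)$.

First colour the damaged pairs of row $j$. Choose their colours independently, from $\mu$ conditioned on their lists, and apply Lemma 3. We forbid conflicts among them, which by (2) have total probability $O(c)$ at each variable. For each undamaged $l'$ we use the load $\sum_{l\text{ damaged}}e_{ll'}(x_l)$. Its mean is $O(\sqrt\xi)$, and the sum of squared weights at each variable is at most $\xi^{1/4}$. We obtain a conflict-free choice with all loads at most $c$.

Arcs to or from the chosen colours exclude a further measure $ct\cdot O(1/t)$. After removing all colours that conflict with the chosen ones, each undamaged list therefore has measure $1-O(c)$.

Normalise these lists. Each colour conflicts with measure $O(\xi^{1/4})$ in each other list. By (4) and (5), the conflict densities at each list sum to at most
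$$(1+O(c))\big((t-k)\mu^2(A)+O(\sqrt\xi)\big)\le1-\kappa/2.$$
The Glock–Sudakov theorem completes row $j$.

This proves Proposition 5, and with it Theorems 2 and 1. ∎

## References

1. M. Bucić, *The uniform Turán density of the tetrahedron*, arXiv:2609.11802.
2. M. Delcourt and L. Postle, *Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings*, arXiv:2204.08981.
3. P. Erdős and V. T. Sós, *On Ramsey–Turán type theorems for hypergraphs*, Combinatorica 2 (1982).
4. F. Garbe, D. Král' and A. Lamaison, *Hypergraphs with minimum positive uniform Turán density*, arXiv:2105.09883.
5. S. Glock and B. Sudakov, *An average degree condition for independent transversals*, arXiv:2003.01683.
6. B. Haeupler, B. Saha and A. Srinivasan, *New constructive aspects of the Lovász local lemma*, J. ACM 58 (2011).
7. D. G. Harris and A. Srinivasan, *A constructive algorithm for the LLL on permutations*, arXiv:1612.02663.
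8. B. Kielak, D. Král', A. Lamaison, H. Liu, X. Shu and Z. Wu, *Solution of uniform Turán's Tetrahedron Problem*, arXiv:2609.08336.
9. A. Lamaison, *Palettes determine uniform Turán density*, arXiv:2408.09643.
10. G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.
11. C. Reiher, *Extremal problems in uniformly dense hypergraphs*, arXiv:1901.04027.
12. V. Rödl, *On universality of graphs with uniformly distributed edges*, Discrete Math. 59 (1986).
13. L. Wu, *A new modified logarithmic Sobolev inequality for Poisson point processes and several applications*, Probab. Theory Related Fields 118 (2000).
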